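\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\Tor}{{\rm Tor}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\begin{center}
{\LARGE\bf Negative Partial Euler Characteristics\\[0.5ex] over Regular Local Rings}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
{\footnotesize {\bf Abstract}. Let $M$ and $N$ be finitely generated modules over a regular
local ring $R$ whose tensor product has finite length. Serre's $\chi_i$-conjecture asserts that
the partial Euler characteristics
$\chi_i(M,N)=\sum_{j\ge i}(-1)^{j-i}\ell(\Tor_j^R(M,N))$ are non-negative. This is known if $R$
is unramified, and if $i=0$. We show that it is false for every $i\ge 1$ and in every positive
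residue characteristic. In particular, the intersection multiplicity of two closed subschemes of
a regular scheme can exceed the length of their intersection. One of our constructions also
gives a counterexample to the rigidity conjecture over a complete intersection of
codimension $2$.}
\end{quote}

\bigskip

\section*{Introduction}

Over a regular local ring containing a field, reduction to the diagonal turns questions about Tor
into questions about Koszul homology. Many inequalities between lengths are proved in this way.
The reduction is not available for ramified rings of mixed characteristic, and Serre's
multiplicity conjectures predict that its consequences hold there all the same. This paper is
about the conjecture which concerns the partial Euler characteristics.

Here is its statement. Let $R$ be a regular local ring, and let $M$, $N$ be finitely generated
(f.\ g.) $R$-modules with $\ell(M\otimes N)<\infty$, where $\ell$ denotes length. For $i\ge 0$, put
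\[\chi_i(M,N) := \sum_{j\ge i}(-1)^{j-i}\,\ell\left(\Tor_j^R(M,N)\right).\]
Thus $\chi_0$ is the intersection multiplicity, and $\chi_1(M,N)=\ell(M\otimes N)-\chi_0(M,N)$.
The $\chi_i$-conjecture says that $\chi_i(M,N)\ge 0$. In its strong form, it adds that, for
$i\ge 1$, equality forces $\Tor_j^R(M,N)=0$ for all $j\ge i$.

Serre \cite{Se} proved the inequality in equal characteristic. Lichtenbaum \cite{Li} proved it
for all unramified $R$, together with the strong form for $i\ge 2$, and Hochster \cite{Ho}
supplied the strong form for $i=1$. For ramified $R$, the conjectures about $\chi_0$ have been
established one after another: vanishing by Roberts \cite{Ro} and Gillet and Soul\'e \cite{GS},
non-negativity by Gabber (see \cite{Be}), and positivity in the recent preprints \cite{OAI} and
\cite{Ma1}. For $i\ge 1$, the ramified case has to our knowledge remained open, and negative
values were known only over singular rings (see \cite{DHM} and \cite{Du}). We prove the
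following result (see Theorem 4.2).

{\em For every prime $p$ and every $i\ge 1$, there are a complete regular local ring $R$ with
residue field $\FF_p$, a f.\ g.\ $R$-module $M$ and an $R$-module $N$ of finite length such that
$\chi_i(M,N)<0$.}

It follows that the assertion about equality fails as well, and that there are counterexamples
in which both modules are cyclic (see Corollary 4.3).

One step of our proof resembles a computation in K\"ock's paper \cite{Ko}. There, the first homology of the
Koszul complex of a second symmetric power vanishes in rank one, and it is determined in every
rank by its cross effect, that is, by its failure to be additive. Here, a similar pattern occurs
for a polynomial instead of a functor. Let us explain how, for $p=2$. Put
$q=\sum_{j=1}^m x_jy_j$. Then
\begin{equation}
q\cdot q-\sum_{j=1}^m y_j^2\cdot x_j^2 = 2c, \qquad \textrm{where}\quad
c=\sum_{j<l}x_jy_jx_ly_l.
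\end{equation}
The polynomial $c$ vanishes for $m=1$, and its cross effect for a sum $q'+q''$ of two quadrics is
$q'q''$. These two facts determine the action of $q$ and $c$ on $B=\FF_2[x,y]/(x_j^2,y_j^2)$.
They imply that, for large $m$, all but an exponentially small part of $B$ is free over
$\FF_2[q,c]/(q^2,c^2)$. So $c$ acts on $B/qB$ with nearly half the full rank.

Now write $h=(h_0,\ldots,h_m)$ for the sequence $(q,x_1^2,\ldots,x_m^2)$, and let
\[R=\ZZ_2[[x,y,a_0,\ldots,a_m]]\big/\big(2-\textstyle\sum_j a_jh_j\big).\]
In this regular ring, the right hand side of (1) equals $\sum_j ca_jh_j$. Hence (1) becomes a
$1$-cycle in the Koszul complex of $h$ whose coefficients involve the free variables $a_j$. For an
$R$-module $N$, this cycle gives a map $H_0(h;N)\ra H_1(h;N)$ whose image dies in
$\Tor_1^R(R/(h),N)$. We construct $N$ so that these two Koszul homology modules have almost the
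same length, while the map has about the same rank as $c$. Then $\Tor_1$ is shorter than
$\Tor_0$, which means that $\chi_2(R/(h),N)<0$. In the actual proof, the square in (1) is replaced
by a high power of $p$.

Section 1 contains the freeness result. In section 2, we construct modules of finite length on
which maps $H_0\ra H_1$ can be prescribed at will. Section 3 combines the two, and section 4
draws the conclusions for Serre's conjecture.

Section 5 gives a second application of the modules of section 2. The rigidity conjecture
(see \cite{PS}) predicted that, for $M$ of finite projective dimension, $\Tor_1(M,N)=0$ implies
$\Tor_j(M,N)=0$ for all $j\ge 1$. Heitmann \cite{He} disproved it, and further conjectures of
\cite{PS} have recently been disproved by Ma \cite{Ma2}. We are not aware of an earlier answer over
complete intersections (see the survey \cite{Da} for this question). We show that rigidity fails
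there already in codimension $2$, even if both modules have finite projective dimension
(see Theorem 5.1).

{\bf Acknowledgments.} That $c$ is non-zero in $B/qB$ is the point of Koblitz's example of an ideal without divided
powers (see \S 3 in \cite{BO}); for the relation with lifting modulo $p^2$, see \cite{Zd}. The
argument that high tensor powers are almost free is familiar from modular representation theory
(see \cite{BS}). The band matrices of section 2 present the simplest modules of Buchsbaum--Rim
type \cite{BR}. Letting the entries of a generic relation act on a suitably chosen module of
finite length is the strategy of \cite{He}.

\bigskip

\section*{\S 1 On the Divided $p$-th Power of a Quadric}

In this section, we introduce the polynomial $c$ and use its cross effect to define a tensor
product of modules. The result needed later is Theorem 1.3: a truncated polynomial ring in many
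variables is almost free over the subalgebra generated by $q$ and $c$.

Let $p$ be a prime, $k=\FF_p$, $P\ge p$ a power of $p$, and $m\ge 1$. We define elements of
$\ZZ[x,y]=\ZZ[x_1,\ldots,x_m,y_1,\ldots,y_m]$ by
\begin{equation}
q:=\sum_{j=1}^m x_jy_j, \qquad c:=\frac1p\Big(q^P-\sum_{j=1}^m x_j^Py_j^P\Big),
\end{equation}
and we put
\[B_m(P):=k[x,y]/(x_1^P,\ldots,x_m^P,y_1^P,\ldots,y_m^P).\]
Using the letters $q$ and $c$ also for two indeterminates, we put
\[\Gamma(P):=k[q,c]/(q^P,c^p).\]
This is a self-injective local ring of dimension $pP$ over $k$. Its socle is spanned by
$q^{P-1}c^{p-1}$. All modules in this section are finite dimensional over $k$.

{\bf Definition 1.1.} Let
\[\sigma(u,v):=\frac1p\big((u+v)^p-u^p-v^p\big)\in uv\,\ZZ[u,v]\]
be the second cross effect of the polynomial $u^p/p$. For $\Gamma(p)$-modules $E$ and $E'$, we make
$E\otimes_kE'$ a $\Gamma(p)$-module by letting $q$ and $c$ act as
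\[q\otimes 1+1\otimes q \qquad\textrm{and}\qquad
c\otimes 1+1\otimes c+\sigma(q\otimes 1,1\otimes q).\]

These two operators commute. Their $p$-th powers vanish, because $k$ has characteristic $p$ and
$\sigma$ is divisible by $u$. The construction is an exact functor in each variable.

{\bf Lemma 1.2.} Let $P=p$ and $m_0:=p^2-1$.\\
(a) If $E$ or $E'$ is free over $\Gamma(p)$, then so is $E\otimes E'$.\\
(b) Multiplication by the polynomials (2) makes $B_m(p)$ a $\Gamma(p)$-module, and we have
$B_{m+m'}(p)\cong B_m(p)\otimes B_{m'}(p)$.\\
(c) The module $B_{m_0}(p)$ has a direct summand isomorphic to $\Gamma(p)$.

{\bf Proof.} (a) Suppose that $E$ is free. Since $\sigma(u,0)=0$, we have $E\otimes k\cong E$. So
a composition series of $E'$ induces a filtration of $E\otimes E'$ with free quotients, and such
a filtration splits. The other case is symmetric.

(b) For $m=1$, we have $c=0$ and $q^p=x_1^py_1^p$. In general, divide the pairs $(x_j,y_j)$ into
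two groups, with associated polynomials $q',c'$ and $q'',c''$. Then (2) gives
\[q=q'+q'' \qquad\textrm{and}\qquad c=c'+c''+\sigma(q',q'').\]
Both assertions follow by induction.

(c) The ring $\ZZ[x,y]/(x_j^p,y_j^p)$ is a free abelian group with a basis of monomials. In this
ring, $pc=q^p$, and hence
\[p^{p-1}\cdot q^{p-1}c^{p-1}=q^{p^2-1}.\]
For $m=m_0$, the monomial $\prod_j x_jy_j$ occurs on the right with coefficient $(p^2-1)!$. The
$p$-adic valuation of this number is $p-1$. Therefore $q^{p-1}c^{p-1}\ne 0$ in $B_{m_0}(p)$. So the
map $\Gamma(p)\ra B_{m_0}(p)$, $1\mapsto 1$, is non-zero on the socle and thus injective. It splits
because $\Gamma(p)$ is self-injective.

{\bf Theorem 1.3.} Let $\theta:=1-p^{2-2m_0}<1$. For all $m$ and $P$, multiplication by the
polynomials (2) makes $B:=B_m(P)$ a $\Gamma(P)$-module, and $B$ has a free $\Gamma(P)$-submodule
whose codimension $s$ satisfies
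\[s\le (pP+1)\,\theta^{\lfloor m/m_0\rfloor}\dim_kB.\]

{\bf Proof.} By Lemma 1.2(c), we have $B_{m_0}(p)\cong\Gamma(p)\oplus E$ with
$\dim E=\theta\dim B_{m_0}(p)$. By Lemma 1.2(a) and (b), $B_m(p)$ is therefore the direct sum of a
free module and a module of dimension $\theta^{\lfloor m/m_0\rfloor}\dim B_m(p)$.

We now pass to arbitrary $P$. The subring of $B$ generated by the $x_j^{P/p}$ and $y_j^{P/p}$ is
isomorphic to $B_m(p)$, and $B$ is free over it. Put $q_1:=\sum_j(x_jy_j)^{P/p}$. In $\ZZ[x,y]$, we
have $q^{P/p}\equiv q_1$ modulo $p$, hence $q^P\equiv q_1^p$ modulo $p^2$, and so
\[c\equiv\frac1p\Big(q_1^p-\sum_jx_j^Py_j^P\Big) \quad\textrm{modulo } p.\]
Thus the elements $q^{P/p}$ and $c$ of $B$ are the elements $q$ and $c$ of the subring $B_m(p)$. In
particular, $B$ is a $\Gamma(P)$-module. Over the subalgebra $\Gamma(p)$ of $\Gamma(P)$ generated
by $q^{P/p}$ and $c$, we obtain
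\[B\cong\Gamma(p)^{r'}\oplus E', \qquad
s':=\dim E'\le\theta^{\lfloor m/m_0\rfloor}\dim B.\]

Let $D:=c^{p-1}B$. By this decomposition, $\dim D\ge pr'$, and the operator $q^{P/p}$ on $D$ has at
most $s'$ Jordan blocks of size less than $p$. Each Jordan block of $q$ of size less than $P$
contains at least one such block of $q^{P/p}$. Hence $q$ has at most $s'$ blocks of size less than
$P$ on $D$. The number $r$ of its blocks of size $P$ therefore satisfies
\[Pr\ge pr'-Ps'.\]
This number $r$ is the rank of $q^{P-1}c^{p-1}$ on $B$. Choose $r$ elements of $B$ whose products
with $q^{P-1}c^{p-1}$ are linearly independent. They define a map $\Gamma(P)^r\ra B$ which is
injective on the socle, hence injective. The codimension of its image is
\[s=p^2r'+s'-pPr\le (pP+1)s'.\]
This proves Theorem 1.3.

\bigskip

\section*{\S 2 Koszul Homology with Prescribed Operations}

Here, we first recall how relations between the generators of an ideal act on Koszul homology.
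Then we construct modules of finite length for which $H_1$ is only slightly larger than $H_0$, and
on which any linear map $H_0\ra H_1$ arises from such a relation.

Let $h_0,\ldots,h_m$ be elements of a commutative ring $R$, and let $N$ be an $R$-module. We write
$H_j(N)$ for the Koszul homology of $h_0,\ldots,h_m$ with coefficients in $N$, and
$e_0,\ldots,e_m$ for the standard basis in degree $1$. The ideal $J=(h_0,\ldots,h_m)$ annihilates
$H_j(N)$.

{\bf Definition 2.1.} Let $a=(a_0,\ldots,a_m)$ be a tuple of $R$-linear endomorphisms of $N$ with
$\sum_jh_ja_j=0$. We denote by
\[[a]:H_0(N)\ra H_1(N)\]
the map induced by $v\mapsto\sum_je_j\otimes a_jv$.

{\bf Lemma 2.2.} We have $\Tor_0^R(R/J,N)=H_0(N)$. There is a surjection
$H_1(N)\ra\Tor_1^R(R/J,N)$ which vanishes on the image of $[z]$ for every $z\in R^{m+1}$ with
$\sum_jh_jz_j=0$.

{\bf Proof.} Take a free resolution of $R/J$ which begins with the map $R^{m+1}\ra R$ given by the
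$h_j$. It shows that $\Tor_1^R(R/J,N)$ is the module of Koszul $1$-cycles in $N^{m+1}$ modulo the
elements $\sum_je_j\otimes z_jv$, where $v\in N$ and $z$ runs through all relations between the
$h_j$. The Koszul relations are among these.

For the rest of this section, let $k$ be any field, $m\ge 1$, $Q:=k[[h_0,\ldots,h_m]]$, and $\fh$
the maximal ideal of $Q$. For a f.\ g.\ $Q$-module $V$, the number $b_j(V):=\dim_kH_j(V)$ is the
$j$-th Betti number of $V$. For $n\ge 1$, let $\varphi_n$ be the $n\times(n+m)$-matrix whose
$(j,l)$-entry is $h_{l-j}$ if $0\le l-j\le m$, and $0$ otherwise. Let $U_n$ be its cokernel.

{\bf Lemma 2.3.} We have $b_0(U_n)=n$, $b_1(U_n)=n+m$, and $\fh^nU_n=0$.

{\bf Proof.} The columns of $\varphi_n$ consist of linear forms and are linearly independent over
$k$. This gives the Betti numbers. Give $h_j$ the weight $j^2$. By the rearrangement inequality, the
maximal minor on the columns $l_1<\ldots<l_n$ has a unique term of least weight, namely
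$h_{l_1-1}h_{l_2-2}\cdots h_{l_n-n}$. Every monomial of degree $n$ arises exactly once in this way.
So the maximal minors generate $\fh^n$, and they annihilate $U_n$ by Cramer's rule.

{\bf Proposition 2.4.} For every $n\ge 1$, there is a $Q$-module $V$ of finite length with a
submodule $U$ such that the following hold.\\
(a) $b_0(V)=n$ and $n\le b_1(V)\le n+2m$.\\
(b) $h_0^{(n+m)(n+1)}V=0$.\\
(c) Every $k$-linear map $H_0(V)\ra H_1(V)$ has the form $[a]$ for $Q$-linear endomorphisms
$a_0,\ldots,a_m$ of $V$ with $\sum_jh_ja_j=0$, $a_j(V)\subseteq U$ and $a_j(U)=0$.

Note that the product of any two endomorphisms as in (c) is zero. In particular, they commute.

{\bf Proof.} Put $d:=n+m$ and $U:=U_d$. We pull back the minimal resolution of $U_n$ along the flat
$k$-algebra endomorphism $h_j\mapsto h_j^d$ of $Q$. This gives an exact sequence
\[Q^b\,\,\stackrel{\psi}{\longrightarrow}\,\,Q^d\,\,\stackrel{\varphi}{\longrightarrow}\,\,
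Q^n\longrightarrow W\longrightarrow 0\]
in which the entries of $\psi$ and $\varphi$ lie in $\fh^d$. By Lemma 2.3, $W$ has finite length and
$h_0^{dn}W=0$. Let $G\subseteq\fh^dQ^n$ be the image of $\varphi$.

Since $\fh^dU=0$, the canonical surjection $Q^d\ra U$ vanishes on the image of $\psi$. So it induces
a surjection $G\ra U$, and this is bijective modulo $\fh$. Let $G'$ be its kernel and $V:=Q^n/G'$.
We obtain an exact sequence
\[0\ra U\ra V\ra W\ra 0.\]
It shows that $V$ has finite length and satisfies (b). Its connecting homomorphism
$H_1(W)\cong G/\fh G\ra H_0(U)$ is bijective. Hence
\begin{equation}
H_1(U)\ra H_1(V)\quad\textrm{is surjective},
\end{equation}
and $b_1(V)\le d+m=n+2m$. We have $b_0(V)=n$ because $G'\subseteq\fh Q^n$, and $b_1(V)\ge n$ because
$G'$ has rank $n$. This proves (a).

Let $v_1,\ldots,v_n\in V$ be the images of the standard basis of $Q^n$, and let a linear map
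$H_0(V)\ra H_1(V)$ be given. By (3), the image of the class of $v_l$ is represented by a cycle
$\sum_je_j\otimes u_{jl}$ with $u_{jl}\in U$. For each $j$, consider the map $Q^n\ra U$ which sends
the $l$-th basis vector to $u_{jl}$. It vanishes on $\fh^dQ^n$, hence on $G$. So it defines an
endomorphism
\[a_j:V\ra W\ra U\subseteq V\]
with $a_j(v_l)=u_{jl}$. The cycle condition says that $\sum_jh_ja_j$ vanishes on every $v_l$, and
$[a]$ is the given map by construction. This proves (c).

\bigskip

\section*{\S 3 Estimating Tor over a Ramified Regular Ring}

We now tensor the modules of section 2 with a lift of the ring $B_m(P)$ of section 1. The result
is a module over a ramified regular local ring, and we bound its first Tor module with $R/J$.

Let $k=\FF_p$ and $m\ge 1$. Let $P$ be the least power of $p$ with $P>4m^4$, so that
$P\le 4pm^4$. Let $q$ and $c$ be given by (2). We put
\[h_0:=q,\qquad h_j:=x_j^P\quad(1\le j\le m),\qquad f:=\sum_{j=0}^ma_jh_j,\]
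where $a_0,\ldots,a_m$ are further variables, and we define
\[R_m:=\ZZ_p[[x,y,a]]/(p-f),\qquad J_m:=(h_0,\ldots,h_m)\subseteq R_m.\]
The local ring $R_m$ has dimension $3m+1$, and its maximal ideal is generated by the $3m+1$
variables. So it is regular. The ideal $J_m$ contains $p$, and $R_m/J_m=k[[x,y,a]]/(h_0,\ldots,h_m)$.
Thus the radical of $J_m$ is $(x_1,\ldots,x_m)$, and $J_m$ has height $m$.

{\bf Theorem 3.1.} There are non-zero $R_m$-modules $N_m$ of finite length such that
\[\limsup_{m\ra\infty}\,\frac{\ell\left(\Tor_1^{R_m}(R_m/J_m,N_m)\right)}
{\ell\left(\Tor_0^{R_m}(R_m/J_m,N_m)\right)}\,\le\,\frac1p.\]

{\bf Proof.} We fix $m$ and drop it from the notation. Let $n:=m^2$, and let $V$ be the module of
Proposition 2.4 over the power series ring $Q$. Since $(n+m)(n+1)\le 4m^4<P$, we have
\begin{equation}
h_0^{P-1}V=0.
\end{equation}
By Proposition 2.4(a) and (c), we can choose endomorphisms $a_0,\ldots,a_m$ of $V$, with all
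products zero and with $\sum_jh_ja_j=0$, such that $[a]:H_0(V)\ra H_1(V)$ is injective.

{\em The module.} Let $\tilde B:=k[[x,y]]/(y_1^P,\ldots,y_m^P)$. It is a $Q$-algebra via
$h_0\mapsto q$ and $h_j\mapsto x_j^P$. It is finite and free over $Q':=k[[h_1,\ldots,h_m]]$, and
$\tilde B\otimes_{Q'}k$ is the ring $B=B_m(P)$. As $q^P=\sum_jx_j^Py_j^P=0$ in $\tilde B$, it is a
module over $\bar Q:=Q/(h_0^P)$. We define
\[N:=\tilde B\otimes_QV.\]
This is a non-zero finite dimensional vector space over $k$. We let $x$ and $y$ act on the first
factor and $a$ on the second. These operators are nilpotent and commute. The polynomials $h_j$ act
through $Q$, so $f$ acts as zero, and so does $p$. Hence $N$ is an $R$-module of finite length.
Lengths over $R$ of its Koszul homology modules are dimensions over $k$.

{\em Its Koszul homology.} Let $\Gamma(P)^r\subseteq B$ be the submodule of codimension $s$ given by
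Theorem 1.3. We lift its basis to elements $\beta_1,\ldots,\beta_r$ of $\tilde B$. The elements
\[c^t\beta_l,\qquad 0\le t\le p-1,\quad 1\le l\le r,\]
define a $\bar Q$-linear map $\bar Q^{pr}\ra\tilde B$. This is a map between finite free
$Q'$-modules which is injective modulo the maximal ideal of $Q'$. So it is injective, and its
cokernel $S$ is free of rank $s$ over $Q'$. Since $\bar Q\cong\Hom_{Q'}(\bar Q,Q')$ as a
$\bar Q$-module, we have $\Ext^1_{\bar Q}(S,\bar Q)\cong\Ext^1_{Q'}(S,Q')=0$. Therefore
$\tilde B\cong\bar Q^{pr}\oplus S$. By (4), we obtain a decomposition of $Q$-modules
\begin{equation}
N=\Big(\bigoplus_{t,l}V_{t,l}\Big)\oplus(S\otimes_QV),\qquad
V_{t,l}:=c^t\beta_l\otimes V\cong V.
\end{equation}
If $\Phi$ is the matrix of $h_0$ in a $Q'$-basis of $S$, then $S$ is the cokernel of the
$s\times s$-matrix $h_0-\Phi$ over $Q$. Combining this with a minimal presentation of $V$, we get a
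presentation of $S\otimes_QV$ with $s\,b_0(V)+s\,b_1(V)$ relations. So (5) and Proposition 2.4(a)
yield
\begin{equation}
\dim H_0(N)\ge prn,\qquad \dim H_1(N)\le pr(n+2m)+2s(n+m).
\end{equation}

{\em The relation.} Define $z\in R^{m+1}$ by
\[z_0:=ca_0-q^{P-1},\qquad z_j:=ca_j+y_j^P\quad(1\le j\le m).\]
By (2), we have
\[\sum_{j=0}^mh_jz_j=cf-\Big(q^P-\sum_{j=1}^mx_j^Py_j^P\Big)=c\,(f-p)=0\quad\textrm{in}\quad R.\]
The elements $y_j^P$ annihilate $N$, and so does $q^{P-1}$ by (4). Hence $z_j$ acts on $N$ as
$ca_j$. In particular,
\[z_j\cdot(c^t\beta_l\otimes v)=c^{t+1}\beta_l\otimes a_jv\qquad\textrm{for all }v\in V.\]
Thus, for $0\le t\le p-2$, the map $[z]$ restricts to the injective map
$[a]:H_0(V_{t,l})\ra H_1(V_{t+1,l})$. The targets are distinct direct summands of $H_1(N)$. So the
rank of $[z]$ is at least $(p-1)rn$. Now Lemma 2.2 and (6) give
\begin{align*}
\ell\left(\Tor_0^R(R/J,N)\right)&\ge prn,\\
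\ell\left(\Tor_1^R(R/J,N)\right)&\le rn+2prm+2s(n+m).
\end{align*}

{\em The limit.} Put $\delta:=(pP+1)\theta^{\lfloor m/m_0\rfloor}$. The numbers $\theta<1$ and $m_0$
depend only on $p$, and $P\le 4pm^4$. So $P\delta\ra 0$ as $m\ra\infty$. By Theorem 1.3, we have
$s\le\delta\,(pPr+s)$. As soon as $\delta<1$, it follows that $r>0$ and
$s/r\le pP\delta/(1-\delta)$. Since $n=m^2$, the quotient in the theorem is then at most
\begin{equation}
\frac1p+\frac2m+\frac{2P\delta}{1-\delta}\Big(1+\frac1m\Big).
\end{equation}
This tends to $1/p$, and Theorem 3.1 is proved.

{\bf Remark 3.2.} We have made no effort to keep the dimension small. For $p=2$, we have $m_0=3$ and
$\theta=15/16$, and the bound (7) is less than $1$ for $m=4500$.

{\bf Remark 3.3.} Both $R/J$ and $N$ are modules over the hypersurface $R/pR=k[[x,y,a]]/(f)$. So
they are also modules over the regular ring $k[[x,y,a]]$, where Serre's inequalities hold. The
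difference between the two regular rings lies in the relation $z$: in $k[[x,y,a]]$, the sum
$\sum_jh_jz_j$ equals $cf$ and does not vanish.

\bigskip

\section*{\S 4 Counterexamples to Serre's Conjecture}

Theorem 3.1 compares $\Tor_1$ with $\Tor_0$. In this section, we use duality to move this
comparison to any two consecutive positive degrees at the end of a resolution. This disproves the
$\chi_i$-conjecture for each $i\ge 1$. We write $N^\vee$ for the Matlis dual of a module $N$ of
finite length.

{\bf Lemma 4.1.} Let $R$ be a Cohen--Macaulay local ring, $i\ge 1$, and $J$ a proper ideal of height
at least $i+1$. There is a f.\ g.\ $R$-module $M$ of projective dimension $i+1$ such that, for every
$R$-module $N$ of finite length,
\[\Tor_{i+1}^R(M,N^\vee)\cong\Tor_0^R(R/J,N)^\vee\quad\textrm{and}\quad
\Tor_i^R(M,N^\vee)\cong\Tor_1^R(R/J,N)^\vee.\]

{\bf Proof.} Let $F.$ be the minimal free resolution of $R/J$, and put $F_j^*:=\Hom_R(F_j,R)$. We have
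$\Ext_R^j(R/J,R)=0$ for $j\le i$. So
\[0\ra F_0^*\ra F_1^*\ra\ldots\ra F_{i+1}^*\]
is a minimal free resolution of the cokernel $M$ of its last map, with $F_0^*$ in degree $i+1$. As
$i\ge 1$, it contains the term $F_2^*$. The assertion now follows from the natural isomorphisms
$F_j^*\otimes N^\vee\cong(F_j\otimes N)^\vee$ and the exactness of Matlis duality.

{\bf Theorem 4.2.} Let $p$ be a prime, $i\ge 1$, and $0<\varepsilon<1-1/p$. For all sufficiently
large $m$, the regular local ring $R=R_m$ has a f.\ g.\ module $M$ of projective dimension $i+1$ and a
module $N$ of finite length such that
\[\ell\left(\Tor_i^R(M,N)\right)<\Big(\frac1p+\varepsilon\Big)\,\ell\left(\Tor_{i+1}^R(M,N)\right).\]
In particular, $\chi_i(M,N)<0$.

{\bf Proof.} Let $m\ge i+1$ be so large that the quotient in Theorem 3.1 is less than
$1/p+\varepsilon$. We apply Lemma 4.1 to the ideal $J_m$, which has height $m$, and take
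$N:=N_m^\vee$. This gives the inequality. All Tor modules of degree greater than $i+1$ vanish, so
\[\chi_i(M,N)=\ell\left(\Tor_i^R(M,N)\right)-\ell\left(\Tor_{i+1}^R(M,N)\right)<0.\]

{\bf Corollary 4.3.} Let $p$ be a prime and $i\ge 1$. Each of the following exists over some complete
regular local ring with residue field $\FF_p$.\\
(a) A non-zero ideal $J$ and a module $N$ of finite length with $\ell(J\otimes N)<\ell(N)$.\\
(b) A f.\ g.\ module $M$ and a module $N$ of finite length with $\chi_i(M,N)=0$ and
$\Tor_i(M,N)\ne 0$.\\
(c) Two cyclic modules whose tensor product has finite length and for which $\chi_i<0$.

For $i=1$, part (c) gives two closed subschemes which meet only in the closed point and whose
intersection multiplicity is greater than the length of their scheme-theoretic intersection.

{\bf Proof.} (a) This follows from Theorem 3.1 and the exact sequence
\[0\ra\Tor_1^R(R/J,N)\ra J\otimes N\ra N\ra\Tor_0^R(R/J,N)\ra 0.\]

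(b) Let $R$, $M$, $N$ be as in Theorem 4.2, and put $\alpha:=\chi_i(M,k)$ and
$\gamma:=-\chi_i(M,N)>0$. The number $\alpha$ is the rank of the $i$-th syzygy module of $M$, so it
is positive. The pair $M$, $N^\alpha\oplus k^\gamma$ has the required properties.

(c) Again let $R$, $M$, $N$ be as in Theorem 4.2, and let $I$ be the annihilator of $N$. For
$t\ge 1$, consider the trivial square-zero extensions
\[A:=R\oplus M\qquad\textrm{and}\qquad A':=R/I\oplus N^t.\]
For large $t$, we have $\chi_i(A,A')=\chi_i(M,R/I)+t\,\chi_i(M,N)<0$ over $R$. The finite local
$R$-algebras $A$ and $A'$ are quotients of power series rings $R[[u]]$ and $R[[v]]$, where $u$ and
$v$ are finite sets of variables. So $A[[v]]$ and $A'[[u]]$ are cyclic modules over the regular ring
$R[[u,v]]$. Two flat base changes give
\[\Tor_j^{R[[u,v]]}(A[[v]],A'[[u]])\cong\Tor_j^{R[[u]]}(A,A'\otimes_RR[[u]])\cong\Tor_j^R(A,A')\]
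for all $j$. The residue field does not change, so these isomorphisms preserve lengths. This
proves (c).

\bigskip

\section*{\S 5 Non-Rigid Modules over Complete Intersections}

In section 3, a single relation was used to remove part of $H_1$. With two relations,
Proposition 2.4 allows us to remove all of it. No arithmetic is needed for this, but the ring is
no longer regular.

{\bf Theorem 5.1.} Let $k$ be any field, and let
\[T:=k[[h_0,\ldots,h_3,\,a_0,\ldots,a_3,\,a'_0,\ldots,a'_3]]\Big/
\Big(\sum_{j=0}^3a_jh_j,\;\sum_{j=0}^3a'_jh_j\Big).\]
Then $T$ is a complete intersection of codimension $2$. There are a f.\ g.\ $T$-module $M$ of
projective dimension $2$ and a f.\ g.\ $T$-module $N$ such that
\[\Tor_1^T(M,N)=0\qquad\textrm{and}\qquad\Tor_2^T(M,N)\ne 0.\]
The module $N$ can be chosen to have finite length. It can also be chosen to have finite projective
dimension.

{\bf Proof.} The two quadrics are irreducible and not proportional, so they form a regular sequence.
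Thus $T$ is a complete intersection of dimension $10$. The ideal $J:=(h_0,\ldots,h_3)$ has height
$2$, since $T/J=k[[a,a']]$ has dimension $8$.

Let $V$ be the module of Proposition 2.4 for $m=3$ and $n=6$. Then $b_1(V)\le 12=2\,b_0(V)$. So there
are two linear maps $H_0(V)\ra H_1(V)$ whose images together span $H_1(V)$. By Proposition 2.4(c),
they have the form $[a]$ and $[a']$, where all products of two of the eight endomorphisms are zero.
This makes $V$ a $T$-module of finite length. Lemma 2.2 gives
\[\Tor_0^T(T/J,V)\cong k^6\qquad\textrm{and}\qquad\Tor_1^T(T/J,V)=0.\]
Lemma 4.1 for $i=1$ now provides $M$, with $N=V^\vee$.

For the last assertion, we use the following theorem of Auslander and Buchweitz \cite{AB}: every
f.\ g.\ module over a Gorenstein local ring embeds into a f.\ g.\ module of finite projective
dimension with a cokernel which is maximal Cohen--Macaulay or zero. Let
\[0\ra V^\vee\ra N'\ra X\ra 0\]
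be such a sequence. As $T$ is Gorenstein, $X$ is a syzygy module of arbitrarily high order. Since
$M$ has finite projective dimension, it follows that $\Tor_j^T(M,X)=0$ for all $j\ge 1$. Hence
$\Tor_j^T(M,N')\cong\Tor_j^T(M,V^\vee)$ for all $j\ge 1$. This proves Theorem 5.1.

{\bf Remark 5.2.} By Lichtenbaum \cite{Li}, modules of finite projective dimension are rigid over
regular local rings and over hypersurfaces containing a field. So the codimension in Theorem 5.1 is
the least possible.

\bigskip

\end{document}
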